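# Point-to-point polymers and a continuous transition density for the critical 2d stochastic heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clark and Mian constructed, on each fixed time interval, an infinite random path measure associated with the critical 2d stochastic heat flow. They left open the construction of a probability measure on paths with a fixed starting point. We construct point-to-point and point-to-plane polymer probability measures for all pinned endpoints simultaneously. They depend continuously on these endpoints, disintegrate the Clark–Mian measure, and are the scaling limits of the mollified polymers. The point-to-plane polymer is a strong Markov diffusion. Relative to singular random reference measures, its transition density is strictly positive and Hölder continuous of every parabolic exponent below one. The flow itself is this density times a product of two random measures.

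## 1. Introduction

### 1.1 Setting

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ on $\mathbb R^2$. Fix a probability density $j\in C_c^\infty(\mathbb R^2)$, and put $J(x)=\int j(y)j(x+y)\,dy$ and $J_\varepsilon=\varepsilon^{-2}J(\cdot/\varepsilon)$. Let $\xi_\varepsilon$ be space-time white noise mollified in space by $\varepsilon^{-2}j(\cdot/\varepsilon)$. Fix $\vartheta\in\mathbb R$ and take the critical coupling
$$\beta_\varepsilon=\frac{2\pi}{\log(1/\varepsilon)}+\frac{\pi(\vartheta+2I_J)}{\log^2(1/\varepsilon)},$$
where $I_J$ is the constant in [CM, (1.6)]. Our estimates use only that, for small $\varepsilon$,
$$\beta_\varepsilon^{-1}\ge \tfrac1{2\pi}\log(1/\varepsilon)-C.\tag{1.1}$$

Paths on $[s,t]$ are extended by constants. They then belong to $\Gamma=C(\mathbb R,\mathbb R^2)$, which carries the complete metric $\sum_{k\ge1}2^{-k}\big(1\wedge\sup_{|u|\le k}|\gamma_u-\gamma'_u|\big)$. The space $\mathcal P(\Gamma)$ of probability measures has the weak topology.

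Write $p=(s,x;t,y)$ for a pair of space-time points with $s<t$, and set
$$d(p,p')=|s-s'|^{1/2}+|t-t'|^{1/2}+|x-x'|+|y-y'|.$$
Let $W_p$ be the Brownian bridge measure of total mass $g_{t-s}(y-x)$, and let $W_{[s,t]}=\int W_p\,dx\,dy$. Define
$$\mathcal E_{s,t}(\gamma)=\exp\Big(\sqrt{\beta_\varepsilon}\int_s^t\xi_\varepsilon(u,\gamma_u)\,du-\tfrac12\beta_\varepsilon J_\varepsilon(0)(t-s)\Big),$$
$$M^\varepsilon_{[s,t]}=\mathcal E_{s,t}W_{[s,t]},\qquad Z^\varepsilon(p)=\int\mathcal E_{s,t}\,dW_p,\qquad P^\varepsilon_p=\frac{\mathcal E_{s,t}W_p}{Z^\varepsilon(p)},$$
and $Z^\varepsilon_{s,t}=Z^\varepsilon(p)\,dx\,dy$.

Given a time window $S<T$, put
$$A^\varepsilon(s,x)=\int Z^\varepsilon(s,x;T,y)\,dy,\qquad B^\varepsilon(t,y)=\int Z^\varepsilon(S,x;t,y)\,dx,$$
$$K^\varepsilon(p)=\frac{Z^\varepsilon(p)}{A^\varepsilon(s,x)B^\varepsilon(t,y)}\qquad(S<s<t<T).$$
The point-to-plane polymer $P^\varepsilon_{s,x;T}$ is Wiener measure started from $(s,x)$, weighted by $\mathcal E_{s,T}/A^\varepsilon(s,x)$. The plane-to-point polymer $P^\varepsilon_{S;t,y}$ is defined symmetrically.

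At fixed $\varepsilon$ we use versions of these objects that are continuous in their parameters. To obtain them, write the paths as affine images of one standard bridge or Brownian motion, apply Kolmogorov's criterion to $\mathcal E$, and use dominated convergence. Identities coming from the Markov property of Brownian motion then hold for all parameters simultaneously.

### 1.2 What was known

Caravenna, Sun and Zygouras [CSZ1] constructed the critical 2d stochastic heat flow (SHF) $Z=(Z_{s,t})$. We use the following two results about it.

**(F1)** (Tsai [T, Proposition 1.5].) As $\varepsilon\to0$, $Z^\varepsilon\to Z$ in law, locally uniformly in $s\le t$, as continuous processes of Radon measures on $\mathbb R^4$ with the vague topology. The flow is independent over disjoint time intervals, and $\mathbb EZ_{s,t}=g_{t-s}(y-x)\,dx\,dy$. The measure $Z_{s,s}$ is Lebesgue measure on the diagonal.

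**(F2)** (Clark and Mian [CM, Theorem 2.11 and Lemma 4.1].) For each fixed $s<t$ there is a random path measure $M_{[s,t]}$, a measurable function of $Z$, characterized as follows. Let $s=t_0<\dots<t_k=t$, let $\varphi_i\in C_c(\mathbb R^2)$, and put $\Phi(\gamma)=\prod_i\varphi_i(\gamma_{t_i})$. Then $M_{[s,t]}(\Phi)$ is the $L^2$ limit, as $\varsigma\downarrow0$, of
$$\Psi_\varsigma(Z)=\int\prod_{i=0}^k\varphi_i(x_i)\;Z_{t_0,t_1}(dx_0,dx_1)\prod_{i=1}^{k-1}g_\varsigma(y_i-x_i)\,Z_{t_i+\varsigma,t_{i+1}}(dy_i,dx_{i+1}).$$

The measure $M_{[s,t]}$ is infinite, and the introduction of [CM] leaves open a normalized version with a fixed starting point. The main later developments are these.

- Clark and Tsai [CT] proved the conditional Gaussian multiplicative chaos structure conjectured in [CM]. They deduced strict positivity, which allows normalization when the endpoints are spread out by fixed functions.
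- Nakashima [N] also proved strict positivity at fixed times. Liu and Xie [LX] obtained all negative moments, and sharp moment bounds on small balls.
- The marginals of the SHF are singular [CSZ2], and its averages around a fixed point tend to zero with diverging logarithmic fluctuations [GT]. Pinning an endpoint therefore produces a ratio $0/0$.
- Gu and Tsai [GT] developed an approximate factorization over geometric time scales. Berger et al. [B+] used it to compare partition functions with different initial distributions, and constructed the centred logarithm of the SHF as a random distribution.

To my knowledge, these works do not construct a polymer with a pinned endpoint, even at a single deterministic point.

### 1.3 New results

For a window $S<T$ define
$$\lambda_s=Z_{s,T}(\,\cdot\times\mathbb R^2),\qquad \nu_t=Z_{S,t}(\mathbb R^2\times\cdot\,),\qquad m_u=M_{[S,T]}(\gamma_u\in\cdot\,).$$

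**Theorem 1.** *Fix $\vartheta\in\mathbb R$ and $S<T$. There are random continuous maps*
$$p\mapsto P_p\in\mathcal P(\Gamma)\quad(s<t),\qquad (s,x)\mapsto P_{s,x;T}\in\mathcal P(\Gamma)\quad(s<T),$$
$$p\mapsto K(p)\in(0,\infty)\quad(S<s<t<T),$$
*all measurable functions of $Z$, with the following properties. The first map does not depend on $S$ or $T$.*

**(a) Scaling limit.** *As $\varepsilon\to0$, $(Z^\varepsilon,P^\varepsilon_\cdot,P^\varepsilon_{\cdot\,;T},K^\varepsilon)$ converges in law to $(Z,P_\cdot,P_{\cdot\,;T},K)$, locally uniformly in the parameters.*

**(b) Disintegration.** *Define, for all $s<t$ at once,*
$$\overline M_{[s,t]}=\int Z_{s,t}(dx,dy)\,P_{s,x;t,y}.$$
*For each $s<t$, $\overline M_{[s,t]}=M_{[s,t]}$ almost surely.*

*Statements (c)–(e) hold on a single event of probability one, for all values of the parameters.*

**(c) Pinning.** *Every $Z_{s,t}$ with $s<t$ has full support. The measure $P_p$ is carried by paths from $(s,x)$ to $(t,y)$, and $P_{s,x;T}$ by paths starting from $(s,x)$. In the weak topology,*
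$$P_p=\lim_{r\downarrow0}\overline M_{[s,t]}\big(\cdot\,\big|\,|\gamma_s-x|<r,\ |\gamma_t-y|<r\big),\qquad P_{s,x;T}=\lim_{r\downarrow0}\overline M_{[s,T]}\big(\cdot\,\big|\,|\gamma_s-x|<r\big).$$

**(d) Factorization.** *The function $\log K$ is locally Hölder continuous of every exponent $\alpha<1$ with respect to $d$. For $S<s<t<T$, the measures $\lambda_s,\nu_t$ are locally finite and*
$$Z_{s,t}(dx,dy)=K(s,x;t,y)\,\lambda_s(dx)\,\nu_t(dy).\tag{1.2}$$

**(e) Markov structure.** *For $S<s=t_0<t_1<\dots<t_k<t<T$ and $z_0=x$,*
$$P_{s,x;T}(\gamma_{t_i}\in dz_i,\ 1\le i\le k)=\prod_{i=1}^kK(t_{i-1},z_{i-1};t_i,z_i)\,m_{t_i}(dz_i),\tag{1.3}$$
$$P_p(\gamma_{t_i}\in dz_i,\ 1\le i\le k)=\frac{K(t_k,z_k;t,y)}{K(p)}\prod_{i=1}^kK(t_{i-1},z_{i-1};t_i,z_i)\,m_{t_i}(dz_i).\tag{1.4}$$
*In particular, for all $s<u<t$,*
$$K(s,x;t,y)=\int K(s,x;u,z)K(u,z;t,y)\,m_u(dz).\tag{1.5}$$
*The family $(P_{s,x;T})$ is strong Markov, and its transition kernels before time $T$ are strong Feller.*

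Theorem 1 answers the question left open in [CM], and it recovers their measure as a mixture of the new ones. Their Chapman–Kolmogorov relation is an $L^2$ limit at fixed times, whereas (1.5) is an ordinary integral identity valid at all times and points. The support statement in (c) settles strict local positivity for all times simultaneously, a question recorded in [N] and answered there for fixed times.

Part (a) is a critical counterpart of the polymer local limit theorem in weak disorder (see [JL]), in which the heat kernel takes the place of $K$. The corresponding polymers in dimension $1+1$ were constructed in [AKQ].

The new measures are not Brownian.

**Theorem 2.** *For fixed $S<u<T$, almost surely $m_u$ is singular with respect to both Lebesgue measure and $\nu_u$. Consequently:*

1. *Almost surely, $P_p$ is singular with respect to $W_p$ for every $p$.*
2. *Almost surely, $M_{[S,u]}$ and the time-$[S,u]$ marginal of $M_{[S,T]}$ are mutually singular.*

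The second assertion was conjectured in [CT, Section 2.1].

### 1.4 Method

The difference between two normalized polymers with nearby starting points is a $2\times2$ determinant of partition functions, divided by a product of partition functions. The $n$th moment of the determinant evolves under the $2n$-particle semigroup, from data that are antisymmetric in $n$ disjoint pairs of particles.

Under the free heat flow such data decay with $n$ extra powers of the length scale. The interaction preserves the antisymmetry and is a small perturbation at each small scale. So for starting points at distance $\rho$, smoothed at scale $\rho$, the determinant is $O(\rho^{1-\delta})$ in every $L^q$. The denominators cost only $\rho^{-\delta}$.

This use of antisymmetry is the main new ingredient. The resolvent estimate in Lemma 2.1 follows the method of [DFT, GQT], and the weighted bound (2.3) is Davies' argument [D]. Iteration over scales is the classical renormalization scheme for parabolic equations [BKL], and geometric time scales were used for the SHF in [GT]. The idea of obtaining negative moments in this model from Gaussian convexity is due to [LX].

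## 2. Decay of antisymmetric data

Fix $N\ge1$. On $L^2(\mathbb R^{2N})$ let
$$H=-\tfrac12\Delta-\beta_\varepsilon\sum_{i<j}J_\varepsilon(z_i-z_j),\qquad Q(t)=e^{-tH},\qquad Q_0(t)=e^{t\Delta/2}.$$
Gaussian integration and the Feynman–Kac formula give
$$\mathbb E\prod_{i=1}^NZ^\varepsilon(s,x_i;t,y_i)=Q(t-s)(x,y).\tag{2.1}$$
The kernel of $Q(t)$ is symmetric and dominates that of $Q_0(t)$. Both semigroups commute with permutations of the particles.

Let $H^{(\rho)}$ and $Q^{(\rho)}$ be obtained by replacing $J_\varepsilon$ with $J_{\varepsilon/\rho}$, keeping $\beta_\varepsilon$ unchanged. Dilation of space by $\rho$ conjugates $Q(\rho^2t)$ to $Q^{(\rho)}(t)$. Unmarked operator norms are on $L^2$.

**Lemma 2.1.** *There is $\rho_*=\rho_*(N)>0$ such that $H^{(\rho)}\ge-1$ whenever $\varepsilon\vee\rho\le\rho_*$. For each $t>0$,*
$$\|Q^{(\rho)}(t)-Q_0(t)\|\to0\qquad\text{as }\varepsilon\vee\rho\to0.$$

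No relation between $\varepsilon$ and $\rho$ is assumed.

*Proof.* Put $\eta=\varepsilon/\rho$ and $G=(1-\frac12\Delta)^{-1}$. For a pair $e=\{i,j\}$, let $U_e$ be multiplication by $J_\eta(w)^{1/2}$, where $w=z_i-z_j$. With $U=(U_e)_e$ we have $1+H^{(\rho)}=G^{-1}-\beta_\varepsilon U^*U$.

*Diagonal terms.* In relative and centre-of-mass coordinates for the pair $e$, we have $G^k\le(1-\Delta_w)^{-k}$ for $k=1,2$ as Fourier multipliers. On $\mathbb R^2$, the kernel of $(1-\Delta)^{-1}$ is at most $\frac1{2\pi}\log^+(1/|w|)+C$, and that of $(1-\Delta)^{-2}$ is bounded. Take Hilbert–Schmidt norms in the variable $w$. Since $J$ is a bounded probability density, this gives
$$\|U_eGU_e\|\le\tfrac1{2\pi}\log^+(1/\eta)+C,\qquad \|U_eG\|^2=\|U_eG^2U_e\|\le C.$$

*Off-diagonal terms.* For $e\ne e'$, complete the relative coordinates $w,w'$ to a linear coordinate system, with dual variables $(k,k',l)$. The symbol of $G$ is at most $C(|k|^2+|k'|^2)^{-1}$. Cauchy–Schwarz in $w$, respectively $w'$, gives
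$$|\widehat{U_ef}(k,k',l)|\le a(k',l),\qquad |\widehat{U_{e'}f'}(k,k',l)|\le a'(k,l),$$
with $\|a\|_{L^2}\le C\|f\|_{L^2}$ and $\|a'\|_{L^2}\le C\|f'\|_{L^2}$. The kernel $(|k|^2+|k'|^2)^{-1}$ defines a bounded operator on $L^2(\mathbb R^2)$ by Schur's test, because
$$\int\frac{dk'}{|k'|\,(|k|^2+|k'|^2)}=\frac{\pi^2}{|k|}.$$
Hence $\|U_eGU_{e'}\|\le C$.

*Conclusion.* These bounds and (1.1) give
$$\beta_\varepsilon^{-1}-\|UGU^*\|\ge\frac1{2\pi}\log\frac1{\varepsilon\vee\rho}-C.$$
For small $\varepsilon\vee\rho$, the operator $1+H^{(\rho)}$ therefore has the nonnegative inverse
$$\mathcal R=G+GU^*(\beta_\varepsilon^{-1}-UGU^*)^{-1}UG,$$
so $H^{(\rho)}\ge-1$. Moreover $\|\mathcal R-G\|\to0$ as $\varepsilon\vee\rho\to0$.

The two semigroups are obtained by applying $v\mapsto e^{t-t/v}$ to $\mathcal R$ and to $G$. This function extends continuously to $[0,2]$, which eventually contains both spectra. Polynomial approximation finishes the proof. ∎

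By scaling, for $\varepsilon\le\rho_*$,
$$H\ge-C,\qquad\text{and}\qquad \|Q(\varsigma)-Q_0(\varsigma)\|\to0\ \text{ as }\varepsilon\vee\varsigma\to0.\tag{2.2}$$

For bounded Lipschitz $\psi$ we have, in the sense of forms,
$$\langle e^{2\psi}f,Hf\rangle=\langle e^\psi f,He^\psi f\rangle-\tfrac12\big\||\nabla\psi|\,e^\psi f\big\|_{L^2}^2.$$
Differentiating $\|e^\psi Q(t)f\|_{L^2}^2$ and applying Gronwall's inequality yields
$$\|e^\psi Q(t)e^{-\psi}\|\le\exp\big(Ct+\tfrac t2\|\nabla\psi\|_\infty^2\big).\tag{2.3}$$
Truncation and Fatou's lemma extend this to all Lipschitz $\psi$. The same bound holds for $Q^{(\rho)}$, with $C=1$, when $\varepsilon\vee\rho\le\rho_*$.

Write $|z|_1=\sum_i|z_i|$ and define
$$\|f\|_{(\rho)}=\rho^N\big\|e^{|z|_1/\rho}f\big\|_{L^2}.$$
This norm is multiplicative under tensor products, and $\|f\|_{(\rho)}=\|\rho^{2N}f(\rho\,\cdot)\|_{(1)}$. Cauchy–Schwarz gives $\|f\|_{L^1}\le C\|f\|_{(\rho)}$. From the definition and (2.3),
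$$\|f\|_{(\rho')}\le(\rho'/\rho)^N\|f\|_{(\rho)}\ \ (\rho'\ge\rho),\qquad \|Q(t)f\|_{(\rho)}\le e^{Ct+Nt/(2\rho^2)}\|f\|_{(\rho)}.\tag{2.4}$$
By translation invariance, the weight may be centred at any point $(x,\dots,x)$.

For $0\le2n\le N$, call $f$ *$n$-alternating* if it changes sign under each of the transpositions $(1\,2),(3\,4),\dots,(2n-1\ \,2n)$. For $n=0$ this is no condition.

**Proposition 2.2.** *Fix $0\le 2n\le N$, $\delta\in(0,1)$ and $\tau<\infty$. There are $C,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, $0<\rho^2\le t\le\tau$ and every $n$-alternating $f$,*
$$\|Q(t)f\|_{(\sqrt t)}\le C\,(\rho/\sqrt t)^{\,n-\delta}\,\|f\|_{(\rho)}.$$

*Proof.* **The free flow.** A monomial of degree less than $n$ involves no variable from at least one of the $n$ pairs. It is invariant under the corresponding transposition, so its integral against $f$ vanishes.

Let $g$ be the standard Gaussian density on $\mathbb R^{2N}$. For $L\ge2$,
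$$\|Q_0(L^2)f\|_{(L)}=\Big\|\int g(\cdot-y/L)f(y)\,dy\Big\|_{(1)}.$$
We may subtract from $g(\cdot-y/L)$ its Taylor polynomial of degree $n-1$ in $y$ (nothing if $n=0$). The remainder has $\|\cdot\|_{(1)}$-norm at most $C(|y|_1/L)^ne^{|y|_1/2}$. By Cauchy–Schwarz,
$$\|Q_0(L^2)f\|_{(L)}\le C_1L^{-n}\|f\|_{(1)},\tag{2.5}$$
with $C_1$ independent of $L$. Fix $L\ge2$ with $L^\delta\ge2C_1$.

**One interacting step.** Let $E=Q^{(\rho)}(L^2)-Q_0(L^2)$ and $\psi(z)=|z|_1$. The kernel of $E$ lies between $0$ and that of $Q^{(\rho)}(L^2)$. Cauchy–Schwarz with respect to this kernel gives
$$\|e^\psi Ee^{-\psi}\|^2\le\|E\|\,\big\|e^{2\psi}Q^{(\rho)}(L^2)e^{-2\psi}\big\|.$$
By Lemma 2.1 and (2.3), the right side tends to zero as $\varepsilon\vee\rho\to0$. So there is $\bar\rho>0$ such that, for $\varepsilon\vee\rho\le\bar\rho$,
$$\|Ef\|_{(L)}\le L^N\|Ef\|_{(1)}\le C_1L^{-n}\|f\|_{(1)}.$$
Adding (2.5) and rescaling, we obtain for all $n$-alternating $f$
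$$\|Q(L^2\rho^2)f\|_{(L\rho)}\le L^{\delta-n}\|f\|_{(\rho)}\qquad(\varepsilon\vee\rho\le\bar\rho).\tag{2.6}$$

**Iteration.** Let $k\ge0$ be the largest integer with $L^k\rho\le\min(\bar\rho,\sqrt t/2)$, or $k=0$ if there is none. Then $c\sqrt t\le L^k\rho\le\sqrt t$, where $c=c(L,\bar\rho,\tau)>0$. Also $t_k:=\sum_{i=1}^kL^{2i}\rho^2\le t$.

Since $Q$ preserves $n$-alternating functions, $k$ applications of (2.6) give
$$\|Q(t_k)f\|_{(L^k\rho)}\le L^{k(\delta-n)}\|f\|_{(\rho)}.$$
By (2.4), evolving for the remaining time $t-t_k$ and changing the scale to $\sqrt t$ costs a bounded factor. ∎

## 3. Hölder estimates uniform in the mollification

From now on $\|\cdot\|_q$ is the norm of $L^q(\mathbb P)$.

### 3.1 Negative moments

The next lemma is a non-sharp form of the moment comparison inequality of Liu and Xie [LX]. We include a proof from Ehrhard's inequality [E].

Let $\mathcal N$ be the standard normal distribution function. Ehrhard's inequality says that $\mathcal N^{-1}$ of the Gaussian measure of a convex set is concave under Minkowski convex combinations. In particular, if $Y$ is a convex function of a finite-dimensional Gaussian vector, then $v\mapsto\mathcal N^{-1}(\mathbb P(Y\le v))$ is concave.

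**Lemma 3.1.** *Let $\pi$ be a deterministic probability measure on paths and $X=\int\mathcal E_{s,t}\,d\pi$. For $q\ge1$,*
$$\mathbb EX^{-q}\le C_q(\mathbb EX^2)^{C_q},$$
*where $C_q$ depends only on $q$.*

*Proof.* Expand the white noise in an orthonormal basis, and let $X_k$ be the conditional expectation of $X$ given the first $k$ coordinates. It is a positive mixture of exponentials of affine functions, so $\log X_k$ is convex. Also $\mathbb EX_k=1$ and $\mathbb EX_k^2\le\Lambda:=\mathbb EX^2$.

If $X_k$ is constant, the bound for $X_k$ is trivial. Otherwise it is unbounded, and $\zeta(v)=\mathcal N^{-1}(\mathbb P(\log X_k\le v))$ is concave with values in $[-\infty,\infty)$.

Put $a=\sqrt{2\log(8\Lambda)}\ge2$. By the Paley–Zygmund inequality,
$$\mathbb P(X_k>1/2)\ge(4\Lambda)^{-1}\ge1-\mathcal N(a),$$
so $\zeta(-1)\le a$. By Markov's inequality,
$$\mathbb P(\log X_k>4a^2)\le e^{-4a^2}\le1-\mathcal N(2a),$$
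so $\zeta(4a^2)\ge2a$. Concavity gives $\zeta(-1-v)\le a-v/(5a)$ for $v\ge0$.

Thus $-\log X_k$ is stochastically dominated by $1+5a(a+\mathsf g)^+$, where $\mathsf g$ is standard normal. Hence
$$\mathbb EX_k^{-q}\le e^q\big(1+(8\Lambda)^{10q+25q^2}\big).$$
Martingale convergence and Fatou's lemma complete the proof. ∎

### 3.2 Smoothed endpoints

Fix $R\ge\max(1,|S|,|T|)$ and let $0<\rho\le(10R)^{-2}$. A *$\rho$-endpoint* is a pair $a=(s,\varphi)$ with $|s|\le R$, of one of two kinds:

- *pinned at $(s,x)$*: $\varphi=g_{r^2}(\cdot-x)$, with $|x|\le R$ and $\rho/2\le r\le\rho$;
- *free*: $\varphi=1$.

For $\rho$-endpoints $a=(s,\varphi)$ and $b=(t,\psi)$, not both free and with $t-s\ge1/R$, put
$$M(a,b;F)=\int\varphi(\gamma_s)\psi(\gamma_t)F(\gamma)\,M^\varepsilon_{[s,t]}(d\gamma),\qquad M(a,b)=M(a,b;1).$$
In the rest of this section, $q\ge1$ and $\delta\in(0,1)$ are arbitrary. The estimates hold for $\varepsilon\le\varepsilon_0$. The constants $C$ and $\varepsilon_0$ may depend on $R,q,\delta$, but not on $\rho$.

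**Lemma 3.2.** $\ \|M(a,b)\|_q+\|M(a,b)^{-1}\|_q\le C\rho^{-\delta}$.

*Proof.* For pinned $\varphi$ we have $\|\varphi^{\otimes N}\|_{(\rho)}\le C$, with the weight centred at $x$. Proposition 2.2 with $n=0$ gives
$$\|Q(t)\varphi^{\otimes N}\|_{L^1}+\|Q(t)\varphi^{\otimes N}\|_{L^2}\le C\rho^{-\delta},\qquad \tfrac1{2R}\le t\le2R.\tag{3.1}$$
By (2.1), $\mathbb EM(a,b)^N=\langle\varphi^{\otimes N},Q(t-s)\psi^{\otimes N}\rangle$. If one endpoint is free, use the $L^1$ bound. If both are pinned, split the time interval in half and use the $L^2$ bound twice. In either case $\mathbb EM(a,b)^N\le C\rho^{-2\delta}$.

The mean of $M(a,b)$ lies between two positive constants. Apply Lemma 3.1 to $M(a,b)/\mathbb EM(a,b)$. Since $N$ and $\delta$ are arbitrary, both claims follow. ∎

**Lemma 3.3 (Determinant estimate).** *Let $a,a'$ be $\rho$-endpoints pinned at $(s,x)$ and $(s',x')$, where $0\le s'-s\le\rho^2$ and $|x-x'|\le\rho$. Let $b,b'$ be $\rho$-endpoints with times at least $s'+1/R$. Let $4\rho^2\le h\le1/(2R)$. Let $F$ be measurable, with $|F|\le1$, and depend only on the path after time $s+h$. Then*
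$$D=M(a,b;F)\,M(a',b')-M(a',b;F)\,M(a,b')$$
*satisfies $\|D\|_q\le C\rho^{1-\delta}h^{-3/2}$.*

*Proof.* Write $a=(s,\varphi)$, $a'=(s',\varphi')$, $b=(t,\psi)$ and $b'=(t',\psi')$. Put $\sigma=s+h$ and $\ell=\sqrt{\sigma-s'}$, so that $h/2\le\ell^2\le h$. Centre all weights at $x$. Define
$$u(z)=\int\varphi(y)Z^\varepsilon(s,y;\sigma,z)\,dy,\qquad v(z)=\int\psi(y)\Big(\int F\,\mathcal E_{\sigma,t}\,dW_{\sigma,z;t,y}\Big)dy.$$
Define $u'$ in the same way from $a'$, and $v'$ from $b'$ with $F$ replaced by $1$. Splitting paths at time $\sigma$ gives
$$D=\langle u\otimes u'-u'\otimes u,\ v\otimes v'\rangle.$$

Take an even integer $n\ge q$ and let $N=2n$. Let $w(z)=\int\varphi(y)Z^\varepsilon(s,y;s',z)\,dy$, with $w=\varphi$ if $s=s'$. The noise is independent over $[s,s']$, $[s',\sigma]$ and $[\sigma,\infty)$. Hence (2.1) gives
$$\mathbb ED^n=\langle Q(\ell^2)f,\Theta\rangle,\qquad f=\mathbb E(w\otimes\varphi'-\varphi'\otimes w)^{\otimes n},\quad \Theta=\mathbb E(v\otimes v')^{\otimes n}.\tag{3.2}$$
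Fubini's theorem applies because the potential is bounded at fixed $\varepsilon$.

The function $f$ is $n$-alternating. It is a signed sum of $2^n$ terms, each equal, up to a permutation of the variables, to $\big(Q(s'-s)\varphi^{\otimes n}\big)\otimes\varphi'^{\otimes n}$. So $\|f\|_{(\rho)}\le C$ by (2.4), and Proposition 2.2 gives
$$\|Q(\ell^2)f\|_{(\ell)}\le C(\rho/\ell)^{n-\delta}.\tag{3.3}$$

To bound $\Theta$, let $\omega(z)=e^{-|z-x|}$ on $\mathbb R^2$, and let $(\tilde v,\tilde v')$ be an independent copy of $(v,v')$. By Cauchy–Schwarz,
$$\|\omega^{\otimes N}\Theta\|_{L^2}^2=\mathbb E\big[\langle\omega v,\omega\tilde v\rangle^n\langle\omega v',\omega\tilde v'\rangle^n\big]\le\|\omega^{\otimes N}\mathbb Ev^{\otimes N}\|_{L^2}\,\|\omega^{\otimes N}\mathbb Ev'^{\otimes N}\|_{L^2}.$$
We have $|\mathbb Ev^{\otimes N}|\le Q(t-\sigma)\psi^{\otimes N}$ and $t-\sigma\ge1/(2R)$. If $b$ is pinned, (3.1) bounds the first factor by $C\rho^{-\delta}$. If $b$ is free, (2.3) with weight $\omega^{\otimes N}$ bounds it by $C$. The second factor is treated in the same way. Thus $\|\omega^{\otimes N}\Theta\|_{L^2}\le C\rho^{-\delta}$.

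Since $\ell\le1$, (3.2) and (3.3) now yield
$$\mathbb ED^n\le\ell^{-N}\|Q(\ell^2)f\|_{(\ell)}\,\|\omega^{\otimes N}\Theta\|_{L^2}\le C\rho^{n-2\delta}\ell^{-3n}.$$
Take $n$th roots. ∎

By time reversal, the same estimate holds for a change of the terminal endpoint.

### 3.3 Removing the smoothing

Let $\mathcal L$ be the set of $1$-Lipschitz functions $F:\Gamma\to[-1,1]$. Given $p$ and $r>0$, take $a=(s,g_{r^2}(\cdot-x))$ and $b=(t,g_{r^2}(\cdot-y))$, and set
$$K^\varepsilon_r(p)=\frac{M(a,b)}{M(a,(T,1))\,M((S,1),b)},\qquad P^\varepsilon_{p,r}(F)=\frac{M(a,b;F)}{M(a,b)}.$$
For the one-sided polymers, replace $b$ by $(T,1)$ or $a$ by $(S,1)$.

**Proposition 3.4.** *Fix $q\ge1$, $\alpha\in(0,1)$ and a compact subset of the relevant parameter domain. There are $C,\varepsilon_0,r_0>0$ such that, for $\varepsilon\le\varepsilon_0$, $r\le r_0$, $F\in\mathcal L$ and $p,p'$ in that set,*
$$\|\log K^\varepsilon(p)\|_q\le C,\qquad \|\log K^\varepsilon(p)-\log K^\varepsilon(p')\|_q\le C\,d(p,p')^\alpha,\tag{3.4}$$
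$$\|P^\varepsilon_p(F)-P^\varepsilon_{p,r}(F)\|_q\le Cr^{1/8},\qquad \|P^\varepsilon_p(F)-P^\varepsilon_{p'}(F)\|_q\le C\,d(p,p')^{1/8}.\tag{3.5}$$
*The bounds (3.5) also hold for $P^\varepsilon_{s,x;T}$ and $P^\varepsilon_{S;t,y}$.*

*Proof.* Choose $R$ large for the compact set. Let $X_r(p)$ be either $\log K_r^\varepsilon(p)$, with $\kappa=\alpha$, or $P^\varepsilon_{p,r}(F)$, with $\kappa=1/8$. We claim that, for small $\rho$,
$$\|X_r(p)-X_{r'}(p')\|_q\le C\rho^\kappa\qquad\text{if }r,r'\in[\rho/2,\rho]\text{ and }d(p,p')\le\rho.\tag{3.6}$$
Change one endpoint at a time. By time reversal, it suffices to replace $a$ by $a'$ as in Lemma 3.3, keeping $b$ fixed.

*The kernel.* The change in $\log K_r^\varepsilon$ is $\log(Y/Y')$, where
$$Y=M(a,b)M(a',(T,1)),\qquad Y'=M(a',b)M(a,(T,1)).$$
We have $|\log(Y/Y')|\le|Y-Y'|(1/Y+1/Y')$. Apply Lemma 3.3 with $F=1$ and $h=1/(2R)$, together with Lemma 3.2 and Hölder's inequality. The resulting bound is $C\rho^{1-3\delta}$, which suffices for small $\delta$.

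*The polymer.* Take $h=\rho^{1/2}$, $\sigma=s+h$ and $F_h(\gamma)=F(\gamma_{\cdot\vee\sigma})$. Lemma 3.3 with $b'=b$ and Lemma 3.2 give
$$\Big\|\frac{M(a,b;F_h)}{M(a,b)}-\frac{M(a',b;F_h)}{M(a',b)}\Big\|_q\le C\rho^{1/4-3\delta}\le C\rho^{1/8}$$
for $\delta\le1/24$.

Outside the set $E_h=\{\sup_{u\le\sigma}|\gamma_u-\gamma_\sigma|>h^{1/4}\}$ we have $|F-F_h|\le h^{1/4}=\rho^{1/8}$. Since $\mathbb EM^\varepsilon_{[s,t]}=W_{[s,t]}$ and $g_{t-\sigma}*\psi\le C$, the Brownian maximal inequality gives $\mathbb EM(a,b;1_{E_h})\le Ce^{-c/\sqrt h}$. The ratio $V=M(a,b;1_{E_h})/M(a,b)$ lies in $[0,1]$, so
$$\mathbb EV^q\le\mathbb EV^{1/2}\le\big(\mathbb EM(a,b;1_{E_h})\;\mathbb EM(a,b)^{-1}\big)^{1/2}.\tag{3.7}$$
This decays faster than any power of $\rho$. The same holds for $a'$, which proves (3.6). The argument allows $b$ to be free, so it covers the one-sided polymers.

*Summing over scales.* At fixed $\varepsilon$, $X_r(p)$ converges in probability as $r\to0$ to its unsmoothed version $X(p)$. Indeed, the unsmoothed partition functions, with or without $F$, are continuous in the spatial endpoints and bounded in $L^1(\mathbb P)$.

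Sum (3.6) over the scales $r,r/2,r/4,\dots$ and use Fatou's lemma. This gives $\|X(p)-X_r(p)\|_q\le Cr^\kappa$. Taking $r$ fixed and using Lemma 3.2, we get $\|X(p)\|_q\le C$. Taking $r=\rho=d(p,p')$ and using (3.6) once more gives the increment bounds for small distances. For the remaining distances they follow from $\|X(p)\|_q\le C$. ∎

## 4. Proof of Theorem 1

Let $\chi(\gamma)=\exp(-\min_{S\le u\le T}|\gamma_u|)$, so that $\chi W_{[S,T]}$ is a finite measure. Consider
$$\mathcal Y^\varepsilon=\big(Z^\varepsilon,\ \chi M^\varepsilon_{[S,T]},\ \log K^\varepsilon,\ P^\varepsilon_\cdot,\ P^\varepsilon_{\cdot\,;T},\ P^\varepsilon_{S;\,\cdot}\big).$$
The second component has the weak topology of finite measures. The others have the topology of locally uniform convergence.

### Step 1. Tightness as $\varepsilon\to0$

The first component is tight by (F1). The second is tight because its mean is the fixed finite measure $\chi W_{[S,T]}$. The third is tight by (3.4) and Kolmogorov's criterion.

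For $P^\varepsilon_\cdot$, fix a compact box of parameters. By (3.5) with large $q$ and Kolmogorov's criterion, a Hölder seminorm of $p\mapsto P_p^\varepsilon(F)$ is bounded in $L^1$, uniformly in $\varepsilon\le\varepsilon_0$ and $F\in\mathcal L$.

Let $\mathcal C_k\subset\Gamma$ be the compact set of paths that are constant on each side of $[-k,k]$ and have supremum norm and $\frac14$-Hölder seminorm at most $k$. Put $F_k=\operatorname{dist}(\cdot,\mathcal C_k)\in\mathcal L$. By (3.5) and the argument of (3.7), for fixed $p$ and $r$,
$$\mathbb EP_p^\varepsilon(F_k)\le Cr^{1/8}+C_r\big(\mathbb EM(a,b;F_k)\big)^{1/2}.$$
The last expectation is a Wiener integral that does not depend on $\varepsilon$, and it tends to zero as $k\to\infty$. Hence $\sup_{\varepsilon\le\varepsilon_0}\mathbb EP^\varepsilon_p(F_k)\to0$. A finite net and the uniform Hölder bound improve this to
$$\lim_{k\to\infty}\ \sup_{\varepsilon\le\varepsilon_0}\ \mathbb E\sup_pP^\varepsilon_p(F_k)=0.$$

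Given $\eta>0$, we can therefore choose $k_1,k_2,\dots$ so that, with probability at least $1-\eta$, all $P_p^\varepsilon$ with $p$ in the box lie in
$$\{\pi\in\mathcal P(\Gamma):\ \pi(F_{k_i})\le2^{-i}\text{ for all }i\}.$$
This set is compact by Prokhorov's theorem, since $\Gamma$ is complete. On it, countably many functions in $\mathcal L$ generate the topology. The Hölder bounds for these functions and the Arzelà–Ascoli theorem give tightness of $P^\varepsilon_\cdot$. The one-sided polymers are handled identically.

Take any sequence $\varepsilon\to0$ along which $\mathcal Y^\varepsilon$ converges in law. By Skorokhod's theorem we may assume that, almost surely,
$$\mathcal Y^\varepsilon\to\big(Z,\ \chi\widetilde M,\ \log K,\ P_\cdot,\ P_{\cdot\,;T},\ P_{S;\,\cdot}\big).$$
In particular $K$ is continuous and strictly positive. Fatou's lemma transfers (3.4) to $\log K$ for every $q$ and $\alpha<1$. Kolmogorov's criterion then gives the regularity in (d).

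Define $\overline M_{[s,t]}$ from this limit as in (b). Step 2 is deterministic on the event of convergence, so its conclusions hold for all parameters simultaneously.

### Step 2. The identities

Endpoint constraints define closed sets of paths, so they pass to the limit.

We next show that $\lambda_s^\varepsilon:=A^\varepsilon(s,x)\,dx$ converges vaguely to $\lambda_s$ for every $s<T$. Fix $0\le\varphi\in C_c(\mathbb R^2)$. Choose $0\le\psi_k\in C_c(\mathbb R^2)$ with $\psi_k\uparrow1$, and set
$$\pi_k(x)=P_{s,x;T}(\psi_k(\gamma_T)),\qquad \pi_k^\varepsilon(x)=P^\varepsilon_{s,x;T}(\psi_k(\gamma_T)).$$
By Dini's theorem, $\pi_k\uparrow1$ uniformly on $\operatorname{supp}\varphi$. For each $k$, $\pi_k^\varepsilon\to\pi_k$ uniformly there. So for all large $k$,
$$\lambda^\varepsilon_s(\varphi)=Z^\varepsilon_{s,T}\big((\varphi/\pi_k^\varepsilon)\otimes\psi_k\big)\longrightarrow Z_{s,T}\big((\varphi/\pi_k)\otimes\psi_k\big)<\infty.$$
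The limit cannot depend on $k$, and letting $k\to\infty$ identifies it as $\lambda_s(\varphi)$. Symmetrically, $\nu^\varepsilon_t:=B^\varepsilon(t,y)\,dy\to\nu_t$ vaguely for every $t>S$.

For $\varphi\in C_c(\mathbb R^4)$ and $F\in C_b(\Gamma)$,
$$M^\varepsilon_{[s,t]}\big(\varphi(\gamma_s,\gamma_t)F\big)=\int\varphi(x,y)P_p^\varepsilon(F)\,Z^\varepsilon_{s,t}(dx,dy)\longrightarrow\overline M_{[s,t]}\big(\varphi(\gamma_s,\gamma_t)F\big).\tag{4.1}$$
In particular $\widetilde M=\overline M_{[S,T]}$. Testing the identity $M^\varepsilon_{[s,T]}=\int\lambda^\varepsilon_s(dx)P^\varepsilon_{s,x;T}$ against the same functions gives
$$\overline M_{[s,T]}=\int\lambda_s(dx)\,P_{s,x;T}.\tag{4.2}$$
The symmetric identity holds for $P_{S;t,y}$.

For $S<u<T$, the time-$u$ marginal of $M^\varepsilon_{[S,T]}$ is $m_u^\varepsilon(dz)=A^\varepsilon(u,z)B^\varepsilon(u,z)\,dz$. If $\varphi\in C_c(\mathbb R^2)$, then $\varphi(\gamma_u)/\chi(\gamma)$ is bounded and continuous. So for every such $u$, $m^\varepsilon_u$ converges vaguely to the time-$u$ marginal of $\overline M_{[S,T]}$. We denote this marginal by $m_u$, as Step 4 will justify.

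By definition, $Z^\varepsilon_{s,t}=K^\varepsilon\,\lambda^\varepsilon_s\otimes\nu^\varepsilon_t$ and
$$K^\varepsilon(s,x;t,y)\,m^\varepsilon_t(dy)=Z^\varepsilon(s,x;t,y)\,\frac{A^\varepsilon(t,y)}{A^\varepsilon(s,x)}\,dy.$$
The factors $A^\varepsilon$ telescope, so (1.2)–(1.4) hold at level $\varepsilon$. Test them against continuous compactly supported functions. The kernels converge locally uniformly to a positive limit, and the measures converge vaguely. Hence (1.2)–(1.4) hold in the limit.

Since $P_p$ has mass one, (1.4) with $k=1$ gives (1.5). By (1.3) and continuity of paths, $(P_{s,x;T})_{s>S}$ is a Markov family. It is weakly continuous in $(s,x)$, so the usual approximation of stopping times from above gives the strong Markov property.

Finally, $K(s,x;t,\cdot)$ is a probability density with respect to $m_t$, and it is pointwise continuous in $(s,x)$. By Scheffé's lemma the transition kernel is continuous in total variation, and hence strong Feller.

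### Step 3. Full support and pinning

Let $u\in(S,T)$ and let $O$ be an open disc. By (F1), $Z$ is continuous and $Z_{u,u}(O\times O)=|O|>0$. So $Z_{u,u+h}(O\times O)>0$ and $Z_{u-h,u}(O\times O)>0$ for small $h$. By (1.2), $\lambda_u(O)>0$ and $\nu_u(O)>0$.

This holds for all $u$ and $O$ simultaneously. Using (1.2) again, with $K>0$, we see that $Z_{s,t}$ has full support for all $S<s<t<T$. This conclusion concerns $Z$ alone, and the window was arbitrary. It therefore holds almost surely for all $s<t$.

The conditioned measures in (c) are thus well defined. By the definition of $\overline M$ and by (4.2), they are averages of $P_{s,x';t,y'}$, respectively $P_{s,x';T}$, over endpoints within distance $r$ of the given ones. Continuity gives the limits in (c).

### Step 4. Identification with the Clark–Mian measure

Fix $\Phi$ as in (F2), and let $X^\varepsilon=M^\varepsilon_{[s,t]}(\Phi)$. On the original probability space, $\Psi_\varsigma(Z^\varepsilon)$ is the conditional expectation of $X^\varepsilon$ given the noise outside $\bigcup_{i=1}^{k-1}(t_i,t_i+\varsigma)$. Therefore
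$$\mathbb E\big(X^\varepsilon-\Psi_\varsigma(Z^\varepsilon)\big)^2=\mathbb E(X^\varepsilon)^2-\mathbb E\Psi_\varsigma(Z^\varepsilon)^2.$$
By (2.1) with $N=2$,
$$\mathbb E(X^\varepsilon)^2=\big\langle\varphi_0^{\otimes2},\ Q(t_1-t_0)\,\varphi_1^{\otimes2}\cdots Q(t_k-t_{k-1})\,\varphi_k^{\otimes2}\big\rangle,$$
where the intermediate functions act by multiplication.

The second moment of $\Psi_\varsigma(Z^\varepsilon)$ is the same expression with $Q(t_{i+1}-t_i)$ replaced by $Q_0(\varsigma)Q(t_{i+1}-t_i-\varsigma)$ for $1\le i<k$. Telescoping and (2.2) give
$$\mathbb E\big(X^\varepsilon-\Psi_\varsigma(Z^\varepsilon)\big)^2\le C\|Q(\varsigma)-Q_0(\varsigma)\|\longrightarrow0\qquad(\varepsilon\vee\varsigma\to0).\tag{4.3}$$
Both variables are functions of $\mathcal Y^\varepsilon$, so (4.3) also holds on the Skorokhod space.

On that space $X^\varepsilon\to\overline M_{[s,t]}(\Phi)$ by (4.1). Also $\Psi_\varsigma(Z^\varepsilon)\to\Psi_\varsigma(Z)$ in probability for fixed $\varsigma$. To see this, insert continuous compactly supported cutoffs in the variables $y_i$, which makes the functional vaguely continuous. By independence and the first moment formula, the cutoff error is small in $L^1$, uniformly in $\varepsilon$ and also for $Z$.

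Fatou's lemma and (4.3) now show that $\Psi_\varsigma(Z)\to\overline M_{[s,t]}(\Phi)$ in $L^2$ as $\varsigma\to0$. By (F2), $\overline M_{[s,t]}(\Phi)=M_{[s,t]}(\Phi)$ almost surely. Countably many $\Phi$ determine these measures, which proves (b).

### Step 5. Uniqueness of the limit

For rational $s<t$, Steps 3 and 4 express $P_p$ as a limit of conditionings of $M_{[s,t]}$. By continuity, the whole map $p\mapsto P_p$ is a measurable function of $Z$. This function depends on neither the subsequence nor the window.

The measures $\overline M_{[s,t]}$ and $\widetilde M$ are then determined by $Z$. So are the one-sided polymers, by (4.2), full support and continuity. In particular $P_{s,x;T}$ does not depend on $S$, so its Markov properties hold for all $s<T$. Finally, $K(s,\cdot\,;t,\cdot)$ is the unique continuous density of $Z_{s,t}$ with respect to the fully supported measure $\lambda_s\otimes\nu_t$.

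All subsequential limits of $\mathcal Y^\varepsilon$ therefore have the same law. This proves (a) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Fix $S<u<T$. For small $\varsigma>0$, let $\mathcal G_\varsigma$ be generated by the flow on $[S,u]$ and on $[u+\varsigma,T]$, and put
$$A_\varsigma(y)=\int g_\varsigma(y'-y)\,\lambda_{u+\varsigma}(dy').$$
This field is independent of $\nu_u$, and the law of $A_\varsigma(y)$ does not depend on $y$. We use three known facts.

1. $\mathbb E[m_u\mid\mathcal G_\varsigma](dy)=A_\varsigma(y)\,\nu_u(dy)$. This is [CM, Proposition 2.10] for the partition $\{S,u,T\}$.
2. Almost surely, $\nu_u$ is singular with respect to Lebesgue measure [CSZ2, Theorem 1.1].
3. $A_\varsigma(0)\to0$ in probability as $\varsigma\to0$. This follows from [GT, Theorem 1.3] and the scaling relation [T, Corollary 1.6].

Let $I_k(y)$ be the dyadic square of side $2^{-k}$ containing $y$. By fact 2, the set
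$$E=\{y:\ 4^k\nu_u(I_k(y))\to\infty\}$$
is Lebesgue null and carries $\nu_u$. It is determined by $\mathcal G_\varsigma$, so fact 1 gives $\mathbb E\,m_u(E^c)=0$. Thus $m_u$ is singular with respect to Lebesgue measure.

Next let $f(y)=\liminf_k m_u(I_k(y))/\nu_u(I_k(y))$. This is a jointly measurable density for the part of $m_u$ that is absolutely continuous with respect to $\nu_u$. For a disc $O$ and $\eta>0$,
$$\begin{aligned}\mathbb E\int_O(f\wedge1)\,d\nu_u&\le\mathbb E\,m_u\big(O\cap\{A_\varsigma\le\eta\}\big)+\mathbb E\,\nu_u\big(O\cap\{A_\varsigma>\eta\}\big)\\&\le|O|\,\big(\eta+\mathbb P(A_\varsigma(0)>\eta)\big).\end{aligned}$$
The second line uses fact 1, independence, and that $\mathbb E\nu_u$ is Lebesgue measure. Let $\varsigma\to0$ and then $\eta\to0$. By fact 3, almost surely $f=0$ holds $\nu_u$-almost everywhere. Hence $m_u\perp\nu_u$.

For assertion 1, work on the event where Theorem 1 and the singularity of $m_u$ hold for all rational $S<u<T$. Given $p$, choose such rationals with $S<s<u<t<T$. By (1.4), the law of $\gamma_u$ under $P_p$ is absolutely continuous with respect to $m_u$, and so it is singular with respect to Lebesgue measure. Under the Brownian bridge it is Gaussian.

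Assertion 2 follows because the two measures in question have time-$u$ marginals $\nu_u$ and $m_u$. ∎
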